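\documentclass[a4paper,12pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\e}{\varepsilon}
\newcommand{\I}{\mathrm{I}}
\newcommand{\II}{\mathrm{II}}
\DeclareMathOperator{\op}{OP}
\DeclareMathOperator{\ad}{ad}
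\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}

\title{The Sharp G\aa rding Inequality on Stratified Lie Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
On $\R^n$ and on compact Lie groups, a pseudodifferential operator of order $m$ with non-negative symbol is bounded from below by an operator of order $m-1$. On graded Lie groups this is known under an additional commutation condition on the symbol. We show that, among the stratified groups, it holds without this condition exactly for the abelian groups and the M\'etivier groups, which include the Heisenberg groups. On every other group of step two the best possible gain is $5-\sqrt{17}=0.876\ldots$ derivatives instead of one. The obstacle is that symbols do not commute with Littlewood--Paley cut-offs, even to leading order.
\end{abstract}

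\section{Introduction}

Every non-negative symbol $\sigma$ of the H\"ormander class $S^m_{1,0}(\R^n\times\R^n)$ satisfies
\begin{equation}\label{garding}
 \re(\op(\sigma)f,f)_{L^2}\ge -C\|f\|_{(m-\theta)/2}^2\qquad\text{for all Schwartz functions }f
\end{equation}
with the gain $\theta=1$, where $\|\cdot\|_s$ is the Sobolev norm of order $s$. This is the sharp G\aa rding inequality of H\"ormander \cite{Ho66}. It was extended to systems by Lax and Nirenberg \cite{LN} and to compact Lie groups by Ruzhansky and Turunen \cite{RT}.

We study \eqref{garding} in the calculus of Fischer and Ruzhansky \cite{FR} on a stratified Lie group $G$. Thus $G$ is simply connected and nilpotent, with Lie algebra $\g=\g_1\oplus\g_2\oplus\cdots$ and $[\g_1,\g_k]=\g_{k+1}$. We identify $G$ with $\g=\R^n$ by exponential coordinates and write $[\alpha]$ for the homogeneous degree of $x^\alpha$. For a basis $X_1,\ldots,X_d$ of $\g_1$, regarded as left-invariant vector fields, let
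\[
 P_k:=-iX_k,\qquad \cL:=P_1^2+\ldots+P_d^2,\qquad \Lambda:=(1+\cL)^{1/2}.
\]
The Sobolev space $H^s$ has the norm $\|f\|_s:=\|\Lambda^sf\|_{L^2}$. For a left-invariant operator $Tf=f*\kappa$ we put $(\Delta^\alpha T)f:=f*(x^\alpha\kappa)$. Let $\cA^m$ be the Fr\'echet space of those $T$ for which
\[
 \Delta^\alpha T:H^{s+m-[\alpha]}\to H^s\quad\text{is bounded for all }\alpha\in\N_0^n,\ s\in\R .
\]
The symbol class $S^m$ consists of the smooth maps $\sigma:G\to\cA^m$ which are bounded together with all their left-invariant derivatives, and
\[
 \op(\sigma)f(x):=(\sigma(x)f)(x).
\]
We call $\sigma$ \emph{non-negative} if $(\sigma(x)f,f)\ge0$ for all $x\in G$ and $f\in\cS(G)$. The group Fourier transform identifies $S^m$ with the class $S^m_{1,0}(G)$ of operator-valued symbols $\sigma(x,\pi)$ in \cite[Section 5.2]{FR}. Non-negativity then means $\sigma(x,\pi)\ge0$.

In 2013 Fischer and Ruzhansky \cite{FR13} obtained \eqref{garding} with $\theta=1$ on graded groups, provided that $\sigma(x,\pi)$ commutes with the spectral measure of a positive Rockland operator such as $\cL$. Without this condition there are G\aa rding inequalities for elliptic symbols and in the semiclassical calculus, see Cardona, Delgado and Ruzhansky \cite{CDR} and Benedetto, Fermanian Kammerer and Fischer \cite{BFF}. The subelliptic calculus on compact groups is treated in \cite{CFR}, with a gain depending on the step. As far as we know, it has remained open whether the commutation condition can be removed, even on the Heisenberg group. We also know of no result giving a positive gain for all non-negative symbols on a non-abelian stratified group. We therefore introduce the following notion:

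\begin{Def}
A gain $\theta>0$ is \emph{admissible on $G$ in order $m$} if for every non-negative $\sigma\in S^m$ there is a constant $C$ such that \eqref{garding} holds.
\end{Def}

For $\theta\le1$ this does not depend on $m$, cf.\ Remark \ref{rem:order}. Which gains are admissible depends on an algebraic property. A group of step two is a \emph{M\'etivier group} \cite{Me} if the form $\lambda([\,\cdot\,,\cdot\,])$ is non-degenerate on $\g_1$ for every $\lambda\in\g_2^*\setminus\{0\}$.

\begin{ex}
The Heisenberg groups $\mathbb H^k$ and all groups of Heisenberg type are M\'etivier groups. The products $\mathbb H^k\times\R$ and $\mathbb H^k\times\mathbb H^l$ are not, and neither are the free groups of step two with at least three generators.
\end{ex}

We prove the following statements, each for every order $m\in\R$.
\begin{enumerate}
\item[i)] \emph{The gain $1$ is admissible on a stratified group $G$ if and only if $G$ is abelian or a M\'etivier group} (Theorems \ref{thm:metivier} and \ref{thm:failure}; the abelian case is \cite{Ho66}). \emph{No larger gain is admissible on a M\'etivier group} (Proposition \ref{prop:one}).
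\item[ii)] \emph{On a group of step two which is not a M\'etivier group, the gain $\theta$ is admissible if and only if}
\[
 \theta\le\theta_*:=5-\sqrt{17}
\]
(Theorems \ref{thm:steptwo} and \ref{thm:optimal}).
\end{enumerate}
We do not determine the optimal gain for groups of step three or more.

The lower bounds use a wave packet argument that resembles the method by which Abels and Pfeuffer \cite{AP}, building on Beals \cite{Be} and Ueberberg \cite{Ue}, characterize non-smooth pseudodifferential operators. After a reduction of the order, they rebuild an operator from its action on translated windows $g_y$ and estimate the result by \emph{finitely many} iterated commutators with the coordinates and derivatives. In \cite{AP} this produces a symbol. Our argument, with a window on both sides, produces a lower bound, and two commutators suffice. This lets us cut $\sigma$ into pieces which are not bounded in $S^m$ and which contain many dyadic frequencies at once. Section \ref{sec:lower} carries this out. For M\'etivier groups the windows are then adapted to the guiding centre of the Landau Hamiltonian.

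The commutator estimates are prepared in Section \ref{sec:comm}. Subsection \ref{sub:window} contains the window argument, and Subsection \ref{sub:cutoff} measures how far a symbol is from commuting with spectral cut-offs. Section \ref{sec:counter} gives the matching counterexamples. Notation and the facts quoted from \cite{FR} are collected in Section \ref{sec:prelim}.

\section{Preliminaries}\label{sec:prelim}

We write $\|\cdot\|$ for Hilbert space norms and operator norms, $\ad(A)T:=[A,T]$ and
\[
 T[f]:=\re(Tf,f).
\]
Inequalities between operators refer to these forms. The component of $x\in G$ in $\g_1=\R^d$ is denoted by $v$. An orthogonal change of the basis of $\g_1$ does not affect $\cL$.

Let $\cD_\mu$ be the unitary operator on $L^2(G)$ given by composition with the dilation by $\mu>0$, and let $T^{(\mu)}:=\cD_\mu T\cD_\mu^{-1}$. Then
\[
 P_k^{(\mu)}=P_k/\mu,\qquad \cD_\mu^{-1}a(v)\cD_\mu=a(v/\mu),\qquad
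 \Delta^\alpha(T^{(\mu)})=\mu^{-[\alpha]}(\Delta^\alpha T)^{(\mu)}.
\]

\subsection{The Calculus on Stratified Groups}

For the next theorem we refer to \cite[Sections 4.3--4.5, 5.2--5.5 and 5.7]{FR}.

\begin{thm}\label{thm:calculus}
The following statements hold, and the maps occurring in them are continuous.
\begin{enumerate}
\item[i)] $\cA^m\cA^{m'}\subseteq\cA^{m+m'}$ and $(\cA^m)^*=\cA^m$. Left-invariant differential operators of homogeneous degree $m$ lie in $\cA^m$. Operators with convolution kernel in $\cS(G)$ lie in every $\cA^m$.
\item[ii)] If $|h^{(k)}(t)|\le C_k(1+t)^{m/2-k}$ for $t\ge0$ and all $k$, then $h(\cL)\in\cA^m$. For $h\in\cS(\R)$ the kernel of $h(\cL)$ is in $\cS(G)$. The kernel of $\Lambda^{-1}$ is integrable.
\item[iii)] For $\sigma\in S^m$ the operator $\op(\sigma)$ maps $\cS(G)$ to $\cS(G)$ and $H^{s+m}$ to $H^s$. If $\tau\in S^{m'}$, then $\op(\sigma)\op(\tau)-\op(\sigma\tau)\in\op S^{m+m'-1}$.
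\item[iv)] For $s\in\N$ the norm $\|f\|_s$ is equivalent to the sum of all $\|P_{k_1}\cdots P_{k_l}f\|$ with $0\le l\le s$.
\end{enumerate}
\end{thm}

A function $a$ which is bounded with all its left-invariant derivatives is a symbol in $S^0$ that commutes with every symbol. By iii),
\begin{equation}\label{commutator}
 (a,\sigma)\mapsto[a,\op(\sigma)]\in\mathscr L(L^2)\quad\text{is continuous in such $a$ and in }\sigma\in S^1.
\end{equation}

\begin{rem}\label{rem:order}
The map $\sigma\mapsto\Lambda^r\sigma\Lambda^r$ is a bijection between the non-negative symbols of $S^m$ and those of $S^{m+2r}$. Moreover $\op(\Lambda^r\sigma\Lambda^r)-\Lambda^r\op(\sigma)\Lambda^r$ has order $m+2r-1$. Hence the admissibility of a gain $\theta\le1$ is independent of the order.
\end{rem}

The counterexamples will be built from dilated operators, for which we need:

\begin{lemma}\label{lem:dilation}
If $m\le0$ and $T$ runs through a bounded subset of $\cA^m$, then the operators $\mu^mT^{(\mu)}$, $\mu\ge1$, are bounded in $\cA^m$.
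\end{lemma}

\begin{proof}
First let $T\in\cA^0$. We have $T=\int\kappa(g)R(g^{-1})\,dg$ with $R(g)f(x):=f(xg)$, and $X_kR(g^{-1})=R(g^{-1})\Ad(g)X_k$. The component of $\Ad(g)X_k$ in $\g_l$ is a polynomial in $g$ of homogeneous degree $l-1$. So $P_kT$ is a finite sum of terms $T'Y$ with $T'\in\cA^{1-l}$ and $Y\in\g_l$. Since $\g_1$ generates $\g$, this gives $P_kT=\sum_lT_{kl}P_l$ with $T_{kl}\in\cA^0$. Consequently $P_kT^{(\mu)}=\sum_lT_{kl}^{(\mu)}P_l$. By iteration $T^{(\mu)}$ is uniformly bounded on $H^s$ for $s\in\N_0$. Duality and interpolation give all $s\in\R$.

For $T\in\cA^m$ write $\Delta^\alpha T=\Lambda^{m'}T_0$ with $m'=m-[\alpha]\le0$ and $T_0\in\cA^0$. Then $\Delta^\alpha(\mu^mT^{(\mu)})=(\mu^2+\cL)^{m'/2}T_0^{(\mu)}$, and $(\mu^2+\cL)^{m'/2}\le\Lambda^{m'}$.
\end{proof}

\subsection{Groups of Step Two}\label{sub:steptwo}

Let $G$ have step two. We write $x=(v,z)\in\R^d\times\R^p$, so that
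\[
 (v,z)(v',z')=(v+v',z+z'+\tfrac12[v,v']).
\]
Put $Z:=-i\nabla_z$ and $B^\lambda_{kl}:=\lambda\cdot[e_k,e_l]$ for $\lambda\in\R^p$. Then
\[
 P=-i\nabla_v-\tfrac12B^Zv,\qquad [P_k,P_l]=-iB^Z_{kl}.
\]
The operators $\tilde P:=P+B^Zv$ generate left translations and therefore commute with every left-invariant $T$. This fact and the group law give
\begin{gather}
 \ad(v_k)T=\Delta_{v_k}T,\qquad \ad(z_l)T=\Delta_{z_l}T+\tfrac12\sum_k[v,e_k]_l\,\Delta_{v_k}T,\label{adx}\\
 \ad(P_k)T=-\sum_lB^Z_{kl}\,\Delta_{v_l}T.\label{adP}
\end{gather}
Here $\Delta_{v_k}$ and $\Delta_{z_l}$ multiply the kernel by $v_k$ and $z_l$.

The Fourier transform in $z$ turns $Z$ into $\lambda$. An operator $T:\cS(G)\to\cS(G)$ commuting with $Z$ then acts on each \emph{fibre} $\cS(\R^d)$ as an operator $T^\lambda$. This operator is defined for every $\lambda$, because a Schwartz function whose transform vanishes at $\lambda$ has the form $\sum_l(Z_l-\lambda_l)f_l$ with $f_l\in\cS(G)$. Moreover $T^\lambda u$ is continuous in $\lambda$. By Plancherel's theorem,
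\begin{equation}\label{fibre}
 T\ge0\quad\text{if and only if}\quad T^\lambda\ge0\ \text{ for every }\lambda\in\R^p.
\end{equation}
In particular all Sobolev estimates for $T\in\cA^m$ hold in each fibre with the same constants. We often omit the index $\lambda$. Since $P_k^2+P_l^2\ge|B^\lambda_{kl}|$ and $[\g_1,\g_1]=\g_2$, there is $c>0$ with
\begin{equation}\label{ground}
 \cL^\lambda\ge c|\lambda|.
\end{equation}
Finally, the operators with convolution kernel in $\cS(G)$ are exactly those with fibres
\begin{equation}\label{weyl}
 T^\lambda=\int k(w,\lambda)\,e^{-iw\cdot P}\,dw,\qquad k\in\cS(\R^d\times\R^p).
\end{equation}

\section{Iterated Commutators}\label{sec:comm}

\subsection{A Lower Bound from Two Commutators}\label{sub:window}

The next lemma is the wave packet proof of the G\aa rding inequality, cf.\ \cite{CF,BFF}. As in \cite{AP}, bounds on iterated commutators take the place of symbol estimates.

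\begin{lemma}\label{lem:window}
Let $x=(x_1,\ldots,x_q)$ denote some or all of the coordinates of $G$. Let $\hat T:\R^q\to\mathscr L(L^2(G))$ be continuous and integrable. Assume that $T_y:=\int e^{iy\cdot\zeta}\hat T(\zeta)\,d\zeta\ge-C_0$ for all $y\in\R^q$, and that
\[
 M_0:=\int|\zeta|^2\|\hat T(\zeta)\|\,d\zeta,\qquad M_2:=\sum_{k,l}\int\|\ad(x_k)\ad(x_l)\hat T(\zeta)\|\,d\zeta
\]
are finite. Then
\[
 T^{\rm sym}:=\int e^{ix\cdot\zeta/2}\,\hat T(\zeta)\,e^{ix\cdot\zeta/2}\,d\zeta\ \ge\ -C_0-\tfrac12\sqrt{M_0M_2}.
\]
\end{lemma}

\begin{proof}
Let $g_y(x):=(\pi\e^2)^{-q/4}e^{-|x-y|^2/(2\e^2)}$. Then $A:=\int g_yT_yg_y\,dy\ge-C_0$, and
\[
 \int e^{iy\cdot\zeta}g_y(x)g_y(x')\,dy=e^{-\e^2|\zeta|^2/4}\,e^{i(x+x')\cdot\zeta/2}\ \mathbb E\,e^{i(x-x')\cdot\xi},
\]
where $\xi$ is a centred Gaussian vector with covariance $(2\e^2)^{-1}\mathrm{Id}$. Comparing Schwartz kernels we find
\[
 A=\int e^{-\e^2|\zeta|^2/4}\,e^{ix\cdot\zeta/2}\ \mathbb E\big[e^{ix\cdot\xi}\hat T(\zeta)e^{-ix\cdot\xi}\big]\,e^{ix\cdot\zeta/2}\,d\zeta .
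\]
We expand the bracket in $\xi$ by Taylor's formula. The linear term has mean zero, and the remainder is bounded by the double commutators. Thus $\|A-T^{\rm sym}\|\le\frac14(\e^2M_0+\e^{-2}M_2)$. It remains to minimize over $\e$.
\end{proof}

\subsection{Commutators with Spectral Cut-Offs}\label{sub:cutoff}

In this subsection $G$ has step two and we work in one fibre. All constants are independent of $\lambda$ and of $\nu\in\N_0$. For $a\in\N_0$ let $E_a$ be the spectral projection of $\Lambda$ for $[2^a,2^{a+1})$.

\begin{Def}
We write $U=O_\nu(\beta)$ if $\|E_aUE_b\|\le C_N\beta\,2^{-N|a-\nu|-N|b-\nu|}$ for all $a,b,N\in\N_0$. We say that $U$ has \emph{order $m$ and size $\beta$} if $\|Uu\|_s\le C_s\beta\|u\|_{s+m}$ for all $s\in\R$.
\end{Def}

In the second case $\|E_aUE_b\|\le C_N\beta\,2^{mb-N|a-b|}$. Hence the product of $O_\nu(\beta')$ with such an operator, on either side, is $O_\nu(2^{m\nu}\beta\beta')$. An operator $O_\nu(\beta)$ has order $0$ and size $\beta$. Moreover
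\begin{equation}\label{orth}
 \sum_\nu|(U_\nu u,u)|\le C\|u\|^2\qquad\text{if }U_\nu=O_\nu(1)\text{ uniformly in }\nu,
\end{equation}
since $|(U_\nu u,u)|\le C(\sum_a2^{-|a-\nu|}\|E_au\|)^2$.

\begin{lemma}\label{lem:cutoff}
Let $\Phi$ be a self-adjoint convolution operator with kernel in $\cS(G)$. Assume that, for some $C_1>0$, it vanishes on the spectral subspace $\{\cL\ge C_1\}$ and is a scalar on $\{\cL\le1/C_1\}$. Put $\Phi_\nu:=\Phi^{(2^\nu)}$. Then
\[
 \ad(\Phi_\nu)^kT=O_\nu\big(2^{m\nu}(4^{-\nu}|\lambda|)^k\big),\qquad k=1,2,
\]
uniformly for $T$ in bounded subsets of $\cA^m$.
\end{lemma}

\begin{proof}
By \eqref{ground} we may assume $|\lambda|\le C4^\nu$, since otherwise $\Phi_\nu=0$. By \eqref{weyl}, $\Phi_\nu=\int k(w)W(w)\,dw$ with $W(w):=\exp(-i2^{-\nu}w\cdot P)$ and $k$ in a bounded subset of $\cS(\R^d)$. The commutator $[P_l,W(w)]$ is $W(w)$ times a scalar of modulus at most
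\[
 C2^{-\nu}|\lambda||w|\le C|\lambda|^{1/2}|w|.
\]
Together with \eqref{ground} and Theorem \ref{thm:calculus} iv), this shows that the norm of $W(w)$ on $H^s$ is at most $C_s(1+|w|)^{|s|}$. We also have
\[
 [W(w),U]=-i2^{-\nu}\int_0^1W(tw)\,[w\cdot P,U]\,W((1-t)w)\,dt .
\]

Take $U=T$. By \eqref{adP}, $[\Phi_\nu,T]$ has order $m-1$ and size $2^{-\nu}|\lambda|$. A further commutator with $P_l$ falls either on $[w\cdot P,T]$, where \eqref{adP} applies again, or on a factor $W$. Taking $U=[\Phi_\nu,T]$, we see that $\ad(\Phi_\nu)^2T$ is the sum of two operators. One has order $m-2$ and size $2^{-2\nu}|\lambda|^2$, and the other has order $m-1$ and size $2^{-3\nu}|\lambda|^2$.

Finally, $E_a(\ad(\Phi_\nu)^kT)E_b$ vanishes if $a,b\le\nu-C$ or if $a,b\ge\nu+C$. In all other cases $|a-\nu|$ and $|b-\nu|$ are at most $|a-b|+C$, and the claim follows.
\end{proof}

We combine this with the IMS localization formula
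\begin{equation}\label{ims}
 \tfrac12(\chi^2T+T\chi^2)=\chi T\chi+\tfrac12\ad(\chi)^2T .
\end{equation}

\begin{cor}\label{cor:ims}
In Lemma \ref{lem:cutoff} let the scalar be zero, and let $T\in\cA^1$ be non-negative and bounded on $L^2$. Then
\[
 \Phi_\nu T\Phi_\nu\le CT+O_\nu(8^{-\nu}|\lambda|^2),
\]
with constants depending only on $\Phi$ and on the seminorms of $T$ in $\cA^1$.
\end{cor}

\begin{proof}
We may assume $\|\Phi\|\le1$. Let $h\in C_c^\infty(\R)$ be real with $h(t)=\sqrt{2-t^2}$ on $[-1,1]$. Adding \eqref{ims} for $\chi=\Phi_\nu$ and $\chi=h(\Phi_\nu)$ gives
\[
 \Phi_\nu T\Phi_\nu\le2T-\tfrac12\ad(\Phi_\nu)^2T-\tfrac12\ad(h(\Phi_\nu))^2T.
\]
By Fourier inversion and Duhamel's formula, the last commutator is an integral of the operators $e^{it\Phi_\nu}(\ad(\Phi_\nu)^2T)e^{it'\Phi_\nu}$ against a finite measure depending only on $h$. Since $e^{it\Phi_\nu}-1=O_\nu(1)$ uniformly in $t$, Lemma \ref{lem:cutoff} bounds both commutators.
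\end{proof}

\section{G\aa rding Inequalities on Groups of Step Two}\label{sec:lower}

In this section $G$ has step two, $0<\theta\le1$, and
\[
 \gamma:=2-\theta/2,\qquad \mu_j:=2^{\gamma j/2}.
\]
We fix an even $\phi\in C_c^\infty(-2,2)$ with $0\le\phi\le1$ and $\phi=1$ on $[-1,1]$ such that $\psi(t):=(\phi(t)^2-\phi(2t)^2)^{1/2}$ is smooth. We also fix a real $\tilde\psi\in C_c^\infty(0,\infty)$ equal to $1$ on $[\frac12,2]$. Put
\[
 \phi_j:=\phi(2^{-j}\sqrt{\cL}),\quad\psi_j:=\psi(2^{-j}\sqrt{\cL}),\quad
 a_j:=\phi(2^{-j}|Z|^{1/\gamma}),\quad b_j:=\psi(2^{-j}|Z|^{1/\gamma}).
\]
The operators $a_j$ and $b_j$ commute with all left-invariant operators. Telescoping $a_j^2\phi_j^2$ gives
\begin{equation}\label{partition}
 1=a_0^2\phi_0^2+\sum_{j\ge1}\big(b_j^2\phi_j^2+a_{j-1}^2\psi_j^2\big).
\end{equation}

\subsection{Decomposition of the Symbol}

Let $\mathscr B\subseteq S^\theta$ be a bounded set of non-negative symbols which vanish for $x$ outside a fixed compact set. All constants below are uniform in $\sigma\in\mathscr B$ and $j\ge1$. The Euclidean Fourier transform in $x$ gives
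\[
 \sigma(x)=\int e^{ix\cdot\zeta}\hat\sigma(\zeta)\,d\zeta,\qquad \op(\sigma)=\int e^{ix\cdot\zeta}\hat\sigma(\zeta)\,d\zeta .
\]
In the second integral $e^{ix\cdot\zeta}$ is a multiplication operator. Every seminorm of $\hat\sigma(\zeta)\in\cA^\theta$ decreases rapidly in $\zeta$. We write $A\lesssim A'$ if $A\le C_N(1+|\zeta|)^{-N}A'$ for all $N$. Define
\[
 \sigma_j^\I:=b_j^2\,\phi_j\sigma\phi_j,\qquad\sigma_j^\II:=a_{j-1}^2\,\psi_j\sigma\psi_j .
\]
Both are non-negative. By \eqref{ground}, $\sigma_j^\I$ lives on the frequencies $c\mu_j\le\Lambda\le C2^j$. These pieces are in general not bounded in $S^\theta$, but their first commutators remain under control:

\begin{lemma}\label{lem:pieces}
For $|\alpha|\le2$ we have $\|\Delta^\alpha\hat\sigma_j^\II\|\lesssim2^{j(\theta-|\alpha|)}$ and
\[
 \|\Delta^\alpha\hat\sigma_j^\I\|\lesssim
 \begin{cases}
 2^{j\theta}&\text{if }\alpha=0,\\
 1&\text{if }|\alpha|=1,\\
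 \mu_j^{\theta-2}&\text{if }|\alpha|=[\alpha]=2,\\
 \mu_j^{-2}&\text{if }|\alpha|=2<[\alpha].
 \end{cases}
\]
\end{lemma}

\begin{proof}
For a function $c(Z)$ we have
\[
 \Delta_{v_k}(cT)=c\,\Delta_{v_k}T,\qquad\Delta_{z_l}(cT)=c\,\Delta_{z_l}T+i(\partial_lc)T.
\]
Each derivative of $a_{j-1}^2$ or $b_j^2$ contributes a factor $\mu_j^{-2}\le2^{-j}$. Theorem \ref{thm:calculus} gives $\|\Delta^\alpha(\psi_j\hat\sigma\psi_j)\|\lesssim2^{j(\theta-[\alpha])}$, which proves the first claim.

For $T:=\phi_j\hat\sigma\phi_j$ we have $\|T\|\lesssim2^{j\theta}\le\mu_j^2$, and all seminorms of $T$ in $\cA^\theta$ are $\lesssim1$. If $\lambda\in\supp b_j$ and $\alpha\ne0$, then \eqref{ground} yields $\|(\Delta^\alpha T)^\lambda\|\lesssim\mu_j^{\theta-[\alpha]}$. This proves the second claim.
\end{proof}

Lemma \ref{lem:window} turns these estimates into lower bounds:

\begin{lemma}\label{lem:lowerpieces}
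We have $\op(\sigma_j^\II)\ge-C$ and $\op(\sigma_j^\I)\ge-C-C2^{-j(\theta^2-10\theta+8)/8}$.
\end{lemma}

\begin{proof}
Let $\sigma_j$ be either piece. Let $\eta=\eta(v)\in C_c^\infty(\R^d)$ be real and equal to $1$ on the supports of the symbols in $\mathscr B$. We use the bound
\begin{equation}\label{duhamel}
 \|[e^{ix\cdot\zeta},T]\|\le\sum_k|\zeta_k|\,\|\ad(x_k)T\|.
\end{equation}
With Fourier inversion for $\eta$ and Lemma \ref{lem:pieces}, it shows that
\[
 \op(\sigma_j)-\eta\op(\sigma_j)\eta=\eta[\eta,\op(\sigma_j)]
\]
is uniformly bounded. Put $T_y:=\eta\sigma_j(y)\eta\ge0$. The factors $v$ in \eqref{adx} are bounded on $\supp\eta$, so Lemma \ref{lem:pieces} controls the commutators of $\hat T$ with all coordinates. By \eqref{duhamel}, $\eta\op(\sigma_j)\eta-T^{\rm sym}$ is uniformly bounded.

Now apply Lemma \ref{lem:window}. For $\sigma_j^\II$ we have $M_0M_2\le C2^{j(2\theta-2)}\le C$. For $\sigma_j^\I$ we have
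\[
 M_0M_2\le C2^{j\theta}\mu_j^{\theta-2}=C2^{-j(\theta^2-10\theta+8)/4}.\qedhere
\]
\end{proof}

\subsection{The Gain $5-\sqrt{17}$}

It remains to add up the pieces.

\begin{prop}\label{prop:sum}
Suppose that for every set $\mathscr B$ as above there is $C$ with $\op(\sigma_j^\I)\ge-C$ for all $\sigma\in\mathscr B$ and $j\ge1$. Then the gain $\theta$ is admissible.
\end{prop}

\begin{proof}
By Remark \ref{rem:order} we must show $\op(\sigma)\ge-C$ for non-negative $\sigma\in S^\theta$. The first two steps prove this uniformly on $\mathscr B$. The third removes the restriction on the support.

\emph{Step 1: the remainder.} By \eqref{partition} and \eqref{ims}, the difference $\sigma^0:=\sigma-\sum_j(\sigma_j^\I+\sigma_j^\II)$ equals
\[
 \tfrac12a_0^2(\phi_0^2\sigma+\sigma\phi_0^2)+\tfrac12\sum_{j\ge1}\big(b_j^2\ad(\phi_j)^2\sigma+a_{j-1}^2\ad(\psi_j)^2\sigma\big).
\]
In the fibre $\lambda$ only indices with $2^{\gamma(j+1)}\ge|\lambda|$ contribute to the sum. Since $\theta-4=-2\gamma$, Lemma \ref{lem:cutoff} gives
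\[
 \|\hat\sigma^0(\zeta)^\lambda\|\lesssim1+\sum_{2^{\gamma(j+1)}\ge|\lambda|}|\lambda|^22^{-2\gamma j}\le C.
\]
Hence $\op(\sigma^0)$ is bounded on $L^2$.

\emph{Step 2: almost orthogonality.} Let $\chi_j:=\tilde\psi(2^{-j}|Z|^{1/\gamma})$ if $\sigma_j=\sigma_j^\I$, and $\chi_j:=\tilde\psi(2^{-j}\sqrt\cL)$ if $\sigma_j=\sigma_j^\II$. Then $\hat\sigma_j=\chi_j\hat\sigma_j=\hat\sigma_j\chi_j$ and $\sum_j\|\chi_jf\|^2\le C\|f\|^2$. Put $e_\zeta(x):=\eta(x)e^{ix\cdot\zeta}$, where $\eta\in C_c^\infty(G)$ equals $1$ on the supports. We have
\begin{equation}\label{offdiag}
 \big|\op(\sigma_j)[f]-\op(\sigma_j)[\chi_jf]\big|\le\int\|\hat\sigma_j(\zeta)\|\,\|\chi_jf\|\,\|[\bar e_\zeta,\chi_j]f\|\,d\zeta .
\end{equation}
We claim that for some $N_0$
\[
 \sum_j4^j\|[\bar e_\zeta,\chi_j]f\|^2\le C(1+|\zeta|)^{N_0}\|f\|^2.
\]
In the first case $\chi_j$ is a convolution in $z$ whose kernel has first absolute moment $C2^{-\gamma j}$. So $\|[\bar e_\zeta,\chi_j]\|\le C(1+|\zeta|)2^{-\gamma j}$, and the claim follows from $\gamma>1$. In the second case the finite sums $\sum_j\pm2^j\chi_j$ are bounded in $\cA^1$. Here the claim follows from \eqref{commutator} by averaging over the signs.

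Since $\|\hat\sigma_j\|\lesssim2^j$, the sum of \eqref{offdiag} over $j$ is at most $C\|f\|^2$. By hypothesis and Lemma \ref{lem:lowerpieces}, $\op(\sigma_j)[\chi_jf]\ge-C\|\chi_jf\|^2$. Together with Step 1 this gives $\op(\sigma)\ge-C$ on $\mathscr B$.

\emph{Step 3: localization.} Let $\sigma\in S^\theta$ be non-negative and $A:=\op(\sigma)$. Take a maximal $1$-separated set $\{y_k\}$ for a left-invariant Riemannian distance. It provides real functions $\eta_k$ with $\sum\eta_k^2=1$, whose supports have bounded overlap and whose translates $\eta_k(y_k\,\cdot\,)$ are bounded in $C_c^\infty(G)$. Apply \eqref{commutator} to $\sum\pm\eta_k$ and average over the signs. This gives $\sum\|[\eta_k,A]f\|^2\le C\|f\|^2$, and therefore
\[
 A[f]\ge\sum_kA[\eta_kf]-C\|f\|^2.
\]
In $A[\eta_kf]$ we may multiply $\sigma$ by a translate of a fixed non-negative cut-off which equals $1$ on $\supp\eta_k$. After left translation by $y_k$ the resulting symbols form a set $\mathscr B$. Hence $A[\eta_kf]\ge-C\|\eta_kf\|^2$ uniformly in $k$.
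\end{proof}

The number $\theta_*$ is a root of $\theta^2-10\theta+8$. So Lemma \ref{lem:lowerpieces} and Proposition \ref{prop:sum} prove:

\begin{thm}\label{thm:steptwo}
Let $G$ be a stratified group of step two, $m\in\R$ and $\sigma\in S^m$ non-negative. Then \eqref{garding} holds with $\theta=5-\sqrt{17}$.
\end{thm}

\subsection{The Full Gain on M\'etivier Groups}

Now let $\theta=1$. We need a uniform lower bound for $\op(\sigma_j^\I)$. Each piece is a bounded operator, so we may take $j$ large. We fix $\lambda\in\supp b_j$. Then $|\lambda|^2$ is comparable to $8^j$, and $\sum_{\nu\ge1}\psi_\nu^2=1$ in this fibre by \eqref{ground}. We freeze the central variable at $y\in\R^p$ and put
\[
 T_w:=\big(\phi_j\sigma(w,y)\phi_j\big)^\lambda=\int e^{iw\cdot\zeta}\hat T(\zeta)\,d\zeta,\qquad w\in\R^d .
\]
The following estimate uses the non-negativity of $T_w$ on a different spatial scale for each frequency.

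\begin{lemma}\label{lem:key}
For every $\e>0$ there is $C_\e$, independent of $\sigma\in\mathscr B$, $j$, $\lambda$, $w$ and $y$, such that for all $k,l$
\[
 |((\partial_{w_k}T_w)P_lu,u)|\le|\lambda|\big(\e\,T_w[u]+C_\e\|u\|^2\big).
\]
\end{lemma}

\begin{proof}
Write $T:=T_w$ and $T':=\partial_{w_k}T_w$. Taylor's formula and $T_{w\pm se_k}\ge0$ give $\pm T'\le s^{-1}T+Cs\Lambda=:Q_s$ for every $s>0$. Hence
\begin{equation}\label{polar}
 |(T'u_1,u_2)|\le Q_s[u_1]+Q_s[u_2].
\end{equation}
Let $\Phi_\nu:=2^{-\nu}\psi_\nu P_l\psi_\nu$ and $\Psi_\nu:=\tilde\psi(2^{-\nu}\sqrt\cL)$. These are dilates of fixed operators to which Corollary \ref{cor:ims} applies. Lemma \ref{lem:cutoff} yields
\begin{align*}
 \psi_\nu^2P_l&=2^\nu\Phi_\nu+\psi_\nu[\psi_\nu,P_l]=2^\nu\Phi_\nu+O_\nu(2^{-\nu}|\lambda|),\\
 T'\Phi_\nu&=\Psi_\nu T'\Phi_\nu+[T',\Psi_\nu]\Phi_\nu=\Psi_\nu T'\Phi_\nu+O_\nu(2^{-\nu}|\lambda|).
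\end{align*}
Since $T'\psi_\nu=0$ for $\nu\ge j+2$, it follows that
\[
 T'P_l=\sum_{1\le\nu\le j+1}\big(2^\nu\Psi_\nu T'\Phi_\nu+O_\nu(|\lambda|)\big).
\]
We apply \eqref{polar} with $s=L4^{-\nu}|\lambda|$, where $L\ge1$, and then Corollary \ref{cor:ims}:
\[
 2^\nu|(T'\Phi_\nu u,\Psi_\nu u)|\le\frac{C8^\nu}{L|\lambda|}\,T[u]+O_\nu(L|\lambda|)[u].
\]
Now sum over $\nu\le j+1$, using $8^j\le C|\lambda|^2$ and \eqref{orth}, and choose $L$ large.
\end{proof}

The M\'etivier condition enters only in the next lemma.

\begin{lemma}\label{lem:fibre}
If $G$ is a M\'etivier group, then $A:=\int e^{iv\cdot\zeta/2}\hat T(\zeta)e^{iv\cdot\zeta/2}\,d\zeta\ge-C$ on $L^2(\R^d)$, uniformly in $\sigma\in\mathscr B$, $j$, $\lambda$ and $y$.
\end{lemma}

\begin{proof}
The matrix $B=B^\lambda$ is invertible with $\|B^{-1}\|\le C/|\lambda|$. We use the classical splitting of the position into guiding centre and cyclotron radius:
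\[
 v=\mathbf c+\mathbf r,\qquad\mathbf c:=B^{-1}\tilde P,\qquad\mathbf r:=-B^{-1}P.
\]
The operators $e^{i\mathbf c\cdot\zeta}$ commute with $\mathbf r$ and with $\hat T$. Hence
\[
 A=\int e^{i\mathbf c\cdot\zeta}\hat S(\zeta)\,d\zeta,\qquad\hat S(\zeta):=e^{i\mathbf r\cdot\zeta/2}\hat T(\zeta)e^{i\mathbf r\cdot\zeta/2}.
\]
A product of $\hat T(\zeta)$ with two components of $\mathbf r$, placed on either side, has norm $\lesssim8^j|\lambda|^{-2}\le C$. By Taylor's formula, $S_w:=\int e^{iw\cdot\zeta}\hat S(\zeta)\,d\zeta$ therefore differs from
\[
 T_w+\tfrac12\sum_k\big(\mathbf r_k\,\partial_{w_k}T_w+(\partial_{w_k}T_w)\,\mathbf r_k\big)
\]
by a uniformly bounded operator. Lemma \ref{lem:key} with a small fixed $\e$ gives $S_w\ge-C$ for all $w$.

We have $[\mathbf c_k,\mathbf c_l]=-i(B^{-1})_{kl}$. In a suitable orthonormal basis, $\mathbf c$ thus consists of canonical pairs with Planck constants at most $C/|\lambda|$. Let $\Pi_w\ge0$ be their coherent state projections, normalized by $\int\Pi_w\,dw=1$. They commute with $\hat S(\zeta)$, and
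\[
 \int e^{iw\cdot\zeta}\,\Pi_w\,dw=e^{-q(\zeta)}e^{i\mathbf c\cdot\zeta},\qquad q(\zeta):=\tfrac14\,\zeta\cdot|B|^{-1}\zeta .
\]
So $\int e^{-q(\zeta)}e^{i\mathbf c\cdot\zeta}\hat S(\zeta)\,d\zeta=\int\Pi_wS_w\,dw\ge-C$. This operator differs from $A$ by at most $C2^j/|\lambda|\le C$ in norm.
\end{proof}

Restoring the dependence on $z$ gives the sharp G\aa rding inequality:

\begin{thm}\label{thm:metivier}
Let $G$ be a M\'etivier group, $m\in\R$ and $\sigma\in S^m$ non-negative. Then \eqref{garding} holds with $\theta=1$.
\end{thm}

\begin{proof}
By Proposition \ref{prop:sum} it suffices to show $A:=\op(\sigma_j^\I)\ge-C$. We first localize in $v$ and then apply Lemma \ref{lem:window} in $z$.

Let $\varrho:=\mu_j^{-1/2}$. Choose a real $g\in C_c^\infty(\{|v|<1\})$ with $\|g\|=1$, and put $g_w(v):=\varrho^{-d/2}g((v-w)/\varrho)$. By Plancherel's theorem,
\[
 \int g_wAg_w\,dw=(2\pi)^{-d}\int|\hat g(\xi)|^2\,e^{iv\cdot\xi/\varrho}Ae^{-iv\cdot\xi/\varrho}\,d\xi .
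\]
As $|\hat g|^2$ is even, Taylor's formula and Lemma \ref{lem:pieces} show that this differs from $A$ by at most $C\varrho^{-2}\mu_j^{-1}=C$. So we only need to bound $A[f]$ for $f$ supported in $\{|v-w|\le\varrho\}$. For $w$ outside a fixed ball this form vanishes. After a left translation and an enlargement of $\mathscr B$ we may therefore assume $w=0$.

Let $\eta(v):=\phi(|v|/\varrho)$, so that $\eta f=f$. Write $\zeta=(\zeta',\zeta'')\in\R^d\times\R^p$ and put
\[
 \hat U(\zeta''):=\int\eta\,e^{iv\cdot\zeta'/2}\,\hat\sigma_j^\I(\zeta)\,e^{iv\cdot\zeta'/2}\,\eta\,d\zeta'.
\]
Lemma \ref{lem:fibre} says that $U_y=\int e^{iy\cdot\zeta''}\hat U(\zeta'')\,d\zeta''\ge-C$ for all $y$. We apply Lemma \ref{lem:window} with the coordinates $z$. By \eqref{adx} and Lemma \ref{lem:pieces},
\[
 M_0\le C2^j,\qquad M_2\le C(\mu_j^{-2}+\varrho^2\mu_j^{-1})\le C2^{-j}.
\]
Hence $U^{\rm sym}\ge-C$. Finally $\eta A\eta-U^{\rm sym}$ is uniformly bounded by \eqref{duhamel} and Lemma \ref{lem:pieces}.
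\end{proof}

\section{Counterexamples}\label{sec:counter}

\subsection{Two Auxiliary Results}

Our constructions give sequences of symbols. A gliding hump argument turns them into a single symbol.

\begin{lemma}\label{lem:hump}
Let $\sC\in\cA^m$ be non-negative. Let $(\tau_\nu)_{\nu\in\N}$ be bounded in $S^m$, with $\tau_\nu\in S^{m-\theta}$ and $\sC+\tau_\nu$ non-negative for each $\nu$. Suppose that for each $\nu$ the form of
\[
 \op(\tau_\nu)+\nu(\sC+\Lambda^{m-\theta})
\]
takes a negative value on $\cS(G)$. Then the gain $\theta$ is not admissible in order $m$.
\end{lemma}

\begin{proof}
Put $r:=(m-\theta)/2$. There are $f_\nu\in\cS(G)$ with $\op(\tau_\nu)[f_\nu]=-1$ and $\sC[f_\nu]+\|f_\nu\|_r^2\le1/\nu$. We choose $c_k\in(0,2^{-k}]$ and $\nu_k$ recursively. First take $c_k$ so small that
\[
 c_k\sup_\nu|\op(\tau_\nu)[f_{\nu_l}]|\le2^{-k}c_l/4\qquad\text{for }l<k.
\]
Then take $\nu_k$ so large that $f=f_{\nu_k}$ satisfies
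\[
 \sC[f]+\sum_{l<k}|\op(\tau_{\nu_l})[f]|+k\|f\|_r^2\le c_k/4 .
\]
This is possible because $\tau_{\nu_l}\in S^{2r}$. The symbol $\sigma:=\sC+\sum_kc_k\tau_{\nu_k}\in S^m$ is non-negative, since $\sum c_k\le1$. It satisfies $\op(\sigma)[f_{\nu_k}]<-k\|f_{\nu_k}\|_r^2$ for all $k$.
\end{proof}

As a first application, Theorem \ref{thm:metivier} cannot be improved:

\begin{prop}\label{prop:one}
On a M\'etivier group no gain $\theta>1$ is admissible in any order $m$.
\end{prop}

\begin{proof}
Fix $\lambda\ne0$ and a Gaussian ground state $u$ of the Landau Hamiltonian $\cL^\lambda$, with eigenvalue $c>0$. Since $(\cL-c)v_1u=-2iP_1u\ne0$, there is a real $h\in C_c^\infty(0,\infty)$ such that $U:=h(\cL)$ satisfies $Uu=0$ and $Uv_1u\ne0$. Let $V:=[v_1,U]$, so that $Vu=-Uv_1u$. The non-negative symbols
\[
 \tau_\mu(x):=\mu^m\big((U+tV)^*(U+tV)\big)^{(\mu)}\Big|_{t=\sin v_1},\qquad\mu\ge1,
\]
have order $-\infty$. They are bounded in $S^m$ by Theorem \ref{thm:calculus} and $V^{(\mu)}=\mu\Delta_{v_1}U^{(\mu)}$. After conjugation with $\cD_\mu$, the value of $\op(\tau_\mu)$ at $u$ in the fibre $\lambda$ is
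\[
 \mu^{m-1}\re(Vu,Uv_1u)+O(\mu^{m-2})=-\mu^{m-1}\|Vu\|^2+O(\mu^{m-2}),
\]
and that of $\Lambda^{m-\theta}$ is $O(\mu^{m-\theta})$. Now apply \eqref{fibre} and Lemma \ref{lem:hump} with $\sC=0$.
\end{proof}

The other two constructions imitate a $2\times2$ system. It is classical that non-negative matrix symbols can have a negative Weyl quantization, cf.\ \cite{Ho79,Br}. We need an example without a mixed term in position and momentum, and the Jaynes--Cummings Hamiltonian \cite{JC} is one. Let
\[
 \Sigma_1:=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad\Sigma_3:=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad D:=-\tfrac i2\,\partial_t .
\]
The standard basis of $\C^2$ is denoted by $\mathbf e_\pm$.

\begin{lemma}\label{lem:model}
\begin{enumerate}
\item[i)] Let $\Xi$ be a symmetric operator in a Hilbert space $\cH$ and $t\in\R$. For $a,b\in\C^2\otimes\cH$, with $a$ in the domain of $\Xi$,
\[
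 \|(\Xi-\Sigma_1)a\|^2+\|(t-\Sigma_3)b\|^2+1600\|a-b\|^2\ge0.99\,\|a\|^2.
\]
\item[ii)] There is $F=(F_+,F_-)\in\cS(\R;\C^2)$ with compactly supported Fourier transform, $\|F\|=1$ and
\[
 \|(D-\Sigma_1)F\|^2+\|(t-\Sigma_3)F\|^2\le0.95 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
i) Replacing $t$ by the nearest point of $[-1,1]$ does not increase the left side, so let $|t|\le1$. Then $\|(t-\Sigma_3)b\|^2\ge\|(t-\Sigma_3)a\|^2-8\|a\|\|a-b\|$. Since $\Sigma_1$ and $\Sigma_3$ anticommute,
\[
 \|(\Xi-\Sigma_1)a\|^2+\|(t-\Sigma_3)a\|^2=\|(\Xi\Sigma_1+t\Sigma_3-1)a\|^2+\|a\|^2 .
\]
The claim follows from $8\|a\|\|a-b\|\le0.01\|a\|^2+1600\|a-b\|^2$.

ii) The unit vectors $h_0:=(2/\pi)^{1/4}e^{-t^2}$ and $h_1:=2th_0$ are eigenfunctions of $D^2+t^2$ with eigenvalues $\frac12$ and $\frac32$. For $\mathbf e:=(1,-i)/\sqrt2$ we have $(D\Sigma_1+t\Sigma_3)h_0\mathbf e=h_1\bar{\mathbf e}$. So for $F=\frac45h_0\mathbf e+\frac35h_1\bar{\mathbf e}$ the left side equals
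\[
 \tfrac{16}{25}\cdot\tfrac12+\tfrac9{25}\cdot\tfrac32-4\cdot\tfrac{12}{25}+2=0.94 .
\]
An approximation in $\cS$ gives the condition on the Fourier transform.
\end{proof}

We shall place the term $\Xi^2$ at a low frequency and the term $t^2$ at a much higher frequency of the same representation. There the symbol class allows a much larger coefficient.

\subsection{Failure of the Full Gain}

In this subsection $G$ is a stratified group of any step which is neither abelian nor a M\'etivier group. We use the following standard facts, cf.\ \cite{CG} and \cite[Sections 4.1 and 4.2]{FR}. Let $\pi$ be the irreducible representation on $\cH$ which the orbit method attaches to $\lambda\in\g^*$. Then $\pi$ vanishes on every ideal contained in $\ker\lambda$, and an element $Y$ which is central modulo such an ideal acts as $i\lambda(Y)$. Moreover $\pi$ maps $C^*(G)$ onto the compact operators. If $\lambda$ does not vanish on $[\g,\g]$, then $\dim\cH=\infty$ and $\pi(\cL)$ has discrete spectrum in $(0,\infty)$. For $Tf=f*\kappa$ we write $\pi(T):=\int\kappa(g)\pi(g^{-1})\,dg$.

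\begin{lemma}\label{lem:rep}
After a rotation of the basis of $\g_1$, there are an infinite-dimensional irreducible unitary representation $\pi$ and a symmetric operator $W=P_1+q$, with $q$ a polynomial in elements of $\g_2$, such that $\pi(W)=0$.
\end{lemma}

\begin{proof}
We first find $k\in\{2,3\}$, $\lambda\in\g_k^*\setminus\{0\}$ and a unit vector $X_1\in\g_1$ with $\lambda([X_1,\g_{k-1}])=0$. Suppose this is impossible for $k=2$. Then $\g_3\ne0$, because $G$ is not a M\'etivier group. Moreover $\ad X:\g_1\to\g_2$ is onto for $X\ne0$ and has a kernel, so $\dim\g_2<\dim\g_1$. For any $\lambda\in\g_3^*\setminus\{0\}$ the map $X\mapsto\lambda([X,\cdot\,])\in\g_2^*$ therefore has a kernel.

Extend $\lambda$ by zero to the other layers and let $\pi$ be the associated representation. If $k=2$, then $\pi(P_1)$ commutes with $\pi(\g)$, and we put $W_0:=P_1$.

If $k=3$, then $\pi(\g_2)$ is commutative and $\pi$ vanishes on $\mathfrak n:=\{Y\in\g_2:\lambda([\g_1,Y])=0\}$. Choose a basis $(Y_a)$ of a complement of $\mathfrak n$ in $\g_2$, and $X^a\in\g_1$ with $\lambda([X^a,Y_b])=\delta_{ab}$. By the Jacobi identity, the form $S(X,X'):=\lambda([X',[X_1,X]])$ on $\g_1$ is symmetric. Put $S_{ab}:=S(X^a,X^b)$. For $X\in\g_1$ and $x_a:=\lambda([X,Y_a])$ we have $S(X,X^b)=\sum_ax_aS_{ab}$. Hence
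\[
 \pi([X_1,X])=\sum_{a,b}x_aS_{ab}\,\pi(Y_b),\qquad\pi([Y_a,X])=-ix_a .
\]
So the image of $W_0:=P_1-\frac12\sum S_{ab}Y_aY_b$ commutes with $\pi(\g_1)$, and thus with $\pi(\g)$.

In both cases $\pi(W_0)$ is a real scalar by Schur's lemma. We subtract it from $W_0$.
\end{proof}

Define a representation of $G$ on $L^2(\R;\cH)$ by
\[
 (\rho(g)F)(s):=\pi(g)F(s+v_1(g)).
\]
Then $\rho(W)=-i\partial_s$. The next lemma is an instance of the transference principle \cite{CW}.

\begin{lemma}\label{lem:transfer}
Let $c_k$ be finitely many bounded functions on $\R$, and let $T_k$ have integrable convolution kernels. If $\sum c_k(v_1)T_k\ge0$ on $L^2(G)$, then $\sum c_k(s)\rho(T_k)\ge0$.
\end{lemma}

\begin{proof}
Write $x=x'\exp(sX_1)$ with $x'$ in the normal subgroup $G':=\{v_1=0\}$. Dilating a fixed function gives unit vectors $\omega_l\in L^2(G')$ with $\|\omega_l(\,\cdot\,g')-\omega_l\|\to0$ for every $g'\in G'$. Define isometries $J_l:L^2(\R;\cH)\to L^2(G;\cH)$ by
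\[
 (J_lF)(x):=\omega_l(x')\pi(x)F(s).
\]
They intertwine $c_k(s)$ and $c_k(v_1)$. Moreover $(J_lF)(xg)=\omega_l(x'g')\pi(x)(\rho(g)F)(s)$, where $g'\in G'$ depends only on $s$ and $g$. By dominated convergence, $\|T_kJ_lF-J_l\rho(T_k)F\|\to0$. Now apply the hypothesis to the components of $J_lF$.
\end{proof}

These tools give the negative half of the classification:

\begin{thm}\label{thm:failure}
Let $G$ be a stratified group which is neither abelian nor a M\'etivier group. For every $m\in\R$ there is a non-negative $\sigma\in S^m$ for which \eqref{garding} fails with $\theta=1$.
\end{thm}

\begin{proof}
By Remark \ref{rem:order} let $m=0$. We choose operators, build the symbols from them, and test them in the representation $\rho$. Let $\e>0$ be a small absolute constant, fixed in Step 3.

\emph{Step 1.} A surjective $*$-homomorphism of $C^*$-algebras maps the unit ball onto the unit ball. We apply this to the $2\times2$ matrices over $C^*(G)$. It follows that every contraction $\cH\to\C^2\otimes\cH$ of finite rank is a norm limit of operators $\pi(U)$, where $U:L^2(G)\to\C^2\otimes L^2(G)$ is a contraction with convolution kernel in $C_c^\infty$.

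Fix orthonormal eigenvectors $w_\pm$ of $\pi(\cL)$, and fix such a $U$ with $\|\pi(U)w_\pm-\mathbf e_\pm\otimes w_+\|\le\e$. Given $M\ge1$, put
\[
 u_\pm:=w_\pm+\sqrt{M^2-1}\,w'_\pm,
\]
where $w'_\pm$ are two further orthonormal eigenvectors with very large eigenvalues. The $u_\pm$ are orthogonal and have norm $M$. Since $\pi(U)$ is compact, we can arrange
\begin{equation}\label{upm}
 \|\pi(U)u_\pm-\mathbf e_\pm\otimes w_+\|\le2\e,\qquad\|\pi(\cL)^{-1/4}u_\pm\|\le C,
\end{equation}
with $C$ independent of $M$. Next choose a contraction $U'$ of the same kind with $\|M^{-1}\pi(U')u_\pm-\mathbf e_\pm\otimes w_+\|\le\e$. Put $\Phi:=e^{-\cL/K^2}$ and $V:=M^{-1}U'\Phi$, with $K\ge1$ so large that
\begin{equation}\label{vpm}
 \|\pi(V)u_\pm-\mathbf e_\pm\otimes w_+\|\le2\e .
\end{equation}

\emph{Step 2.} For $\delta>0$ and $t\in\R$ define a self-adjoint operator $Q_t$ with kernel in $\cS(G)$ by
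\begin{align*}
 Q_t[f]:={}&\|(\delta^{-1}W-\Sigma_1)Uf\|^2+\|(t-\Sigma_3)Vf\|^2+1600\|(U-V)f\|^2-0.99\|Uf\|^2\\
 &+t^2\big(M^{-2}\|\Phi f\|^2-\|Vf\|^2\big).
\end{align*}
It is non-negative by Lemma \ref{lem:model} i) and $\|U'\|\le1$. Put $\mu:=2M/\delta^2$ and
\[
 \tau(x):=\delta^2Q_t^{(\mu)}\Big|_{t=M\delta^{-1}\sin v_1}
 =\big(U^*W^2U+(\sin v_1)^2\Phi^2+O_M(\delta)\big)^{(\mu)}.
\]
For fixed $M$ the term $O_M(\delta)$ tends to zero in $S^0$ as $\delta\to0$. The operator $U^*W^2U$ is independent of $M$, and $\Phi^2=(e^{-2\cL})^{(K)}$. By Lemma \ref{lem:dilation}, the symbols $\tau$ for $M\in\N$ are bounded in $S^0$ if each $\delta=\delta(M)$ is small enough. Each of them has order $-\infty$.

\emph{Step 3.} Conjugation with $\cD_\mu$ removes the dilation and replaces $\sin v_1$ by $\sin(v_1/\mu)$. We pass to $\rho$ and use the variable $t=\delta s/2$. Then $\delta^{-1}\rho(W)=D$, and $M\delta^{-1}\sin(s/\mu)=M\delta^{-1}\sin(\delta t/M)$. This function is dominated by $|t|$ and tends to $t$ as $\delta\to0$. For $T$ with integrable kernel, $\rho(T)$ commutes with $D$ and tends strongly to $\pi(T)$.

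Take $F$ from Lemma \ref{lem:model} and $\mathbf F:=\sum_\pm F_\pm(t)u_\pm$. The value of the transferred form $\delta^{-2}\op(\tau)$ at $\mathbf F$ tends to
\begin{align*}
 &\|(D-\Sigma_1)\pi(U)\mathbf F\|^2+\|(t-\Sigma_3)\pi(V)\mathbf F\|^2+1600\|\pi(U-V)\mathbf F\|^2-0.99\|\pi(U)\mathbf F\|^2\\
 &\qquad+M^{-2}\|t\,\pi(\Phi)\mathbf F\|^2-\|t\,\pi(V)\mathbf F\|^2 .
\end{align*}
Here $M^{-1}\|t\,\pi(\Phi)\mathbf F\|\le\|tF\|$. By \eqref{upm} and \eqref{vpm}, the limit is at most $0.95-0.99+C\e$ with $C$ depending only on $F$. We fix $\e$ so that this is less than $-0.02$.

The operator $\Lambda^{-1}$ has become $\rho((1+\mu^2\cL)^{-1/2})$. At the frequency $\xi$ dual to $s$, the representation $\rho$ acts as $\pi_\xi:=e^{i\xi v_1}\pi$. On the spectrum of $\mathbf F$ we have $|\xi|\le C\delta$. For small $\delta$ this gives $\pi_\xi(\cL)\ge\frac12\pi(\cL)-\xi^2\ge\frac14\pi(\cL)$. By operator monotonicity and \eqref{upm}, the value of the transferred $\Lambda^{-1}$ at $\mathbf F$ is at most $C/\mu\le C\delta^2/M$.

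By Lemma \ref{lem:transfer}, the form of $\op(\tau)+cM\Lambda^{-1}$ therefore takes a negative value for small $\delta$, with $c>0$ independent of $M$. Lemma \ref{lem:hump} with $\sC=0$ completes the proof.
\end{proof}

\subsection{Optimality of the Gain $5-\sqrt{17}$}

We now make the construction quantitative. Let $G$ have step two and not be a M\'etivier group. Let $\theta_*<\theta\le1$ and $m:=\theta-1$.

There is $\lambda_0$ such that $B^{\lambda_0}$ is singular and non-zero. After scaling $\lambda_0$ and rotating the basis, $B^{\lambda_0}$ has the entries $B_{12}=1$, $B_{1k}=B_{2k}=0$ for $k\ge3$, and $B_{3k}=0$ for all $k$. For $\lambda$ near $\lambda_0$ and $k\ge3$ put
\[
 \beta:=B_{12}^\lambda,\qquad\alpha_k:=B^\lambda_{1k}/\beta,\qquad P_k':=P_k-\beta^{-1}B^\lambda_{k2}P_1-\alpha_kP_2 .
\]
The $P_k'$ commute with $P_1$ and $P_2$. By the Stone--von Neumann theorem the fibre is a space $L^2(\R_y;\cH')$ in which $P_2=y$, $P_1=-i\beta\partial_y$, and the $P_k'$ act on $\cH'$. At $\lambda_0$ we have $\alpha=0$ and $\cH'=L^2(\R_{v_3})\otimes\cH''$. There $P_3'=-i\partial_{v_3}$, and the $P_k'$ with $k\ge4$ act on $\cH''$.

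Fix a unit vector $\varphi\in\cH''$. Choose a probability density $g_0\in C_c^\infty(\R^{d-2})$ with support so close to $0$ that, at $\lambda_0$,
\begin{equation}\label{narrow}
 \Big\|\int g_0(w)\exp\Big(-i\sum_{k\ge4}w_kP_k'\Big)\varphi\,dw\Big\|^2\ge0.999 .
\end{equation}
Let $\chi\in C_c^\infty(\R^p)$ satisfy $0\le\chi\le1$ and $\chi(\lambda_0)=1$, with support close to $\lambda_0$. Put
\[
 \Gamma:=\chi(\lambda)\int g_0(w)\,e^{-iw\cdot P'}\,dw .
\]
This is a contraction on $\cH'$. Every monomial in $P'$ times $\Gamma$ or $\Gamma^*$ is bounded uniformly in $\lambda$. With probability densities $g_\pm\in C_c^\infty(\{\pm y>0\})$ we set
\[
 \ell u:=(\ell_+u,\ell_-u),\qquad\ell_\pm u:=\Gamma\int g_\pm(y)u(y)\,dy .
\]
Finally let $p_t(y):=\sqrt\pi\,(2t/\pi-y)$, $\Omega(y):=(1+y^2)^{-2}$ and $c_*:=\pi^2/4-1$. Then
\begin{equation}\label{moments}
 \int_{\pm y>0}p_t^2\,\Omega\,dy=(t\mp1)^2+c_* .
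\end{equation}

The symbol will consist of a low frequency part, a high frequency part and a coupling. These are the self-adjoint operators given by
\begin{align*}
 \sL_\delta^\lambda[u]&:=\|(P_3'-\delta\Sigma_1)\ell u\|^2-(c_*+0.98)\,\delta^2\|\ell u\|^2,\\
 \sH_{K,t}&:=1.001\,K^{-1}\big(p_t(P_2)\Lambda^{-4}p_t(P_2)\big)^{(K)},\\
 \sC&:=P_1P_2\,\Lambda^{\theta-5}P_2P_1\ \in\cA^m .
\end{align*}
The operator $\sL_\delta$ is a polynomial in $\delta$ whose coefficients have kernels in $\cS(G)$. Indeed, their fibres are linear combinations of products of a rank one operator on $L^2(\R_y)$, built from $g_\pm$, with $\Gamma^*(P_3')^k\Gamma$, $k\le2$. The first factor is an integral of $e^{-i(w_1P_1+w_2P_2)}$ against a Schwartz function depending smoothly on $\lambda$. The second is an integral of $e^{-iw\cdot P'}$ against a test function of $(w,\lambda)$. A linear substitution, smooth in $\lambda$, brings the product into the form \eqref{weyl}.

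The coupling forces $u$ to be nearly constant on each half-line $0<\pm y\le CK$. The two constants play the role of $\C^2$ in Lemma \ref{lem:model}.

\begin{lemma}\label{lem:positive}
If $\supp\chi$ is small enough, there is $\e\in(0,1]$ such that
\[
 \sC+\sL_\delta+\delta^2\sH_{K,t}\ge0\qquad\text{for }\delta^2:=\e K^{\theta-4},\text{ all large }K\text{ and all }t\in\R .
\]
\end{lemma}

\begin{proof}
By \eqref{fibre} we may work in a fibre, and only $\lambda\in\supp\chi$ needs an argument. Choose $\eta_\pm\in C_c^\infty(\{\pm y>0\})$ with $0\le\eta_\pm\le1$ such that
\[
 h_\pm:=\int p_t^2\,\Omega\,\eta_\pm\,dy\ge0.9999\,\big((t\mp1)^2+c_*\big)\qquad\text{for all }t.
\]
This is possible since \eqref{moments} is comparable to $1+t^2$. The probability densities $G_\pm:=p_t^2\Omega\eta_\pm/h_\pm$ are bounded in $C_c^\infty(\{\pm y>0\})$ uniformly in $t$. For $u\in\cS(\R^d)$ put
\[
 b_\pm:=\Gamma\int K^{-1}G_\pm(y/K)\,u(y)\,dy,\qquad b:=(b_+,b_-).
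\]
We show that $\sH_{K,t}$ controls $b$ and that $\sC$ controls $b-\ell u$.

Let $\mathcal E:=\sum_\pm h_\pm\|b_\pm\|^2$ and $f(y):=K^{-1/2}\sum_\pm(p_t\Omega\eta_\pm)(y/K)\,\Gamma^*b_\pm$. Then
\[
 \mathcal E=\big(K^{-1/2}p_t(y/K)u,f\big)\le\big(\sH_{K,t}[u]/1.001\big)^{1/2}\,\|(1+\cL/K^2)f\| .
\]
The operator $\cL-(1+|\alpha|^2)y^2$ is a polynomial in $y$, $P_1$ and $P'$ of degree at most one in $y$. It maps $f$ to a vector of norm at most $CK(1+|t|)\|b\|\le CK\mathcal E^{1/2}$. Moreover $\|(1+y^2/K^2)f\|^2\le\mathcal E$. Therefore
\[
 \|(1+\cL/K^2)f\|\le(1+|\alpha|^2+C/K)\,\mathcal E^{1/2}.
\]
For small $\supp\chi$ and large $K$ we conclude
\begin{equation}\label{high}
 \sH_{K,t}[u]\ge\|(t-\Sigma_3)b\|^2+c_*\|b\|^2 .
\end{equation}

Next, $g_\pm(y)-K^{-1}G_\pm(y/K)$ has integral zero. Its primitive $\vartheta$ is supported in $\{c\le\pm y\le CK\}$ and satisfies $|\vartheta^{(k)}(y)|\le C_k|y|^{-k}$. Integration by parts gives
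\[
 b_\pm-\ell_\pm u=\frac i\beta\,\Gamma\int\frac{\vartheta(y)}y\,(P_2P_1u)(y)\,dy .
\]
Hence $\|b_\pm-\ell_\pm u\|\le C\,\sC[u]^{1/2}\sup\|(\vartheta/y)\otimes\Gamma^*\omega\|_{(5-\theta)/2}$, the supremum being over unit vectors $\omega\in\cH'$. Split $\vartheta/y$ smoothly into pieces supported where $|y|$ is comparable to $2^k$, with $1\le2^k\le CK$. The $k$-th piece contributes at most $C2^{k(s-1/2)}$ to the norm in $H^s$ for $s=0$ and $s=3$, and by interpolation for $0\le s\le3$. Summation over $k$ yields
\begin{equation}\label{coupling}
 \|b-\ell u\|^2\le CK^{4-\theta}\,\sC[u].
\end{equation}

We have $c_*\|b\|^2\ge(c_*-0.01)\|\ell u\|^2-C\|b-\ell u\|^2$. Lemma \ref{lem:model} i) with $\Xi=P_3'/\delta$, together with \eqref{high} and \eqref{coupling}, now gives
\[
 \sL_\delta[u]+\delta^2\sH_{K,t}[u]\ge-C\delta^2\|b-\ell u\|^2\ge-C\e\,\sC[u].
\]
It suffices to take $C\e\le1$.
\end{proof}

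We can now show that Theorem \ref{thm:steptwo} is optimal:

\begin{thm}\label{thm:optimal}
Let $G$ be a stratified group of step two which is not a M\'etivier group. For every $m\in\R$ and $\theta>5-\sqrt{17}$ there is a non-negative $\sigma\in S^m$ for which \eqref{garding} fails.
\end{thm}

\begin{proof}
Admissibility passes to smaller gains. By Remark \ref{rem:order} we may thus assume $\theta\le1$ and $m=\theta-1$. With $\e$ and $\delta$ from Lemma \ref{lem:positive} put
\[
 \mu:=2K^2/\delta=2\e^{-1/2}K^{4-\theta/2},\qquad
 \tau_K(x):=\mu^m\big(\sL_\delta+\delta^2\sH_{K,t}\big)^{(\mu)}\Big|_{t=K^2\sin v_3}.
\]

We first check the structural assumptions of Lemma \ref{lem:hump}. Since
\[
 \sC\ge P_1P_2(\mu^2+\cL)^{(\theta-5)/2}P_2P_1=\mu^m\sC^{(\mu)},
\]
the symbol $\sC+\tau_K$ is non-negative for large $K$. The high frequency part of $\tau_K$ is a sum of terms
\[
 \e K^{2k-4}(\sin v_3)^k\,(\mu K)^mT_k^{(\mu K)},\qquad k=0,1,2,
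\]
with fixed $T_k\in\cA^{-2}\subseteq\cA^m$. So each $\tau_K$ lies in $S^{-2}\subseteq S^{m-\theta}$, and the family is bounded in $S^m$ by Lemma \ref{lem:dilation}.

It remains to find negative values. We conjugate with $\cD_\mu$ and work in the fibre $\lambda_0$. All operators involved are bounded on $L^2$, so any $L^2$ function may serve as a test function. We use the variable $t=\delta v_3/2$. Then $P_3=\delta D$, and $K^2\sin(v_3/\mu)=K^2\sin(t/K^2)$. This function is dominated by $|t|$ and tends to $t$ as $K\to\infty$. With $F$ from Lemma \ref{lem:model}, the cut-off $\phi$ from Section \ref{sec:lower} and a fixed $R\ge1$, let
\[
 u(y,t):=\phi\big(y/(RK)\big)\,F_\pm(t)\,\varphi\qquad\text{for }\pm y>0 .
\]

For large $K$ we have $\ell u=\Gamma(F\varphi)$. The operator $\Gamma$ commutes with $D$ and tends strongly to the operator in \eqref{narrow}. Consequently
\[
 \limsup_{K\to\infty}\delta^{-2}\sL_\delta[u]\le\|(D-\Sigma_1)F\|^2-c_*-0.98+0.003 .
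\]

For the high frequency part we replace $y$ by $Ky$. Then $K^{-1/2}u$ becomes the fixed function $\phi(y/R)F_\pm(t)\varphi$, and $\cL/K^2$ becomes
\[
 y^2-K^{-4}\partial_y^2+K^{-2}\Big(\delta^2D^2+\sum_{k\ge4}P_k^2\Big).
\]
This tends to $y^2$ on a core of $y^2$. So $(1+\cL/K^2)^{-2}\to\Omega(y)$ strongly. By \eqref{moments}, the form of $\sH_{K,\cdot}$, quantized with $K^2\sin(t/K^2)$, has at $u$ a limit which is at most
\[
 1.001\big(\|(t-\Sigma_3)F\|^2+c_*\big)\le\|(t-\Sigma_3)F\|^2+c_*+0.003 .
\]
Adding the two parts, we obtain for large $K$
\begin{equation}\label{negative}
 \big(\cD_\mu^{-1}\op(\tau_K)\cD_\mu\big)[u]\le-0.02\,\mu^m\delta^2 .
\end{equation}

By interpolation, $\|\Lambda^{-s}f\|\le C\|(1+|y|)^{-s}f\|$ for $0\le s\le3$. The jump of $u$ at $y=0$ does not contribute to $P_2P_1u=-iy\partial_yu$. Hence $P_2P_1u$ is a bounded function of $y$, supported in $RK\le|y|\le2RK$. As $\cL^{\lambda_0}\ge1$, we get
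\begin{align*}
 (\cD_\mu^{-1}\sC\,\cD_\mu)[u]&\le C\mu^m(RK)^{\theta-4}\le CR^{\theta-4}\,\mu^m\delta^2,\\
 (\cD_\mu^{-1}\Lambda^{-1}\cD_\mu)[u]&\le C\mu^{-1}\log(RK)\le CK^{(\theta^2-10\theta+8)/2}\log(RK)\,\mu^m\delta^2,
\end{align*}
with $C$ independent of $R$ and $K$. The exponent $\theta^2-10\theta+8$ is negative because $\theta_*<\theta\le1$.

Given $\nu$, choose first $R$ and then $K$ large. By \eqref{negative} and \eqref{fibre}, the form of $\op(\tau_K)+\nu(\sC+\Lambda^{-1})$ then takes a negative value on $\cS(G)$. Lemma \ref{lem:hump} gives the claim.
\end{proof}

\end{document}
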